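\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\Es}{E_{\mathrm s}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Dipolar Ising ferromagnets]{Spontaneous magnetization of three-dimensional dipolar Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that three-dimensional Ising spins coupled by exchange and by the full dipole--dipole interaction are spontaneously magnetized at low temperature. On the simple cubic lattice this holds for every exchange constant above the threshold at which a flat domain wall has zero energy. On the body-centered and face-centered cubic lattices it holds for every nonnegative exchange constant, so that dipolar forces alone produce ferromagnetism. The result persists in a weak transverse field. The proof uses a variational principle for the stray field energy to show that the mean cost of reversing a domain is controlled by its surface area.

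\medskip
\noindent\textbf{Keywords.} Ferromagnetism, dipolar interaction, stray field, phase transitions, reflection positivity
\end{abstract}

\maketitle

\section{Introduction}

Every magnetic moment creates a dipole field. In most ferromagnets the resulting interaction is much weaker than exchange, but its slow decay lets it govern the behavior at large scales. It splits a sample into domains and makes the response to an applied field depend on the shape. It can even destroy ferromagnetism: a two-dimensional Ising ferromagnet with moments normal to the plane has no spontaneous magnetization at any positive temperature, however weak the dipolar coupling \cite{BCK}. In three dimensions spontaneous magnetization is taken for granted, and it is the starting point of micromagnetics. To our knowledge, it has not been derived from a three-dimensional model that includes the dipolar forces.

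The standard model of a uniaxial dipolar ferromagnet \cite{LK,KB} has spins $\sigma_x=\pm1$ directed along $e_3$ at the sites of a lattice. In a sample $V$ and an applied field $h$, its energy is
\begin{equation}\label{model}
 \frac12\sum_{x\ne y\in V}\bigl(D(x-y)-J(x-y)\bigr)\sigma_x\sigma_y-h\sum_{x\in V}\sigma_x,
 \qquad D(x):=\frac{|x|^2-3x_3^2}{|x|^5}.
\end{equation}
Here $J$ is the exchange interaction, and the strength of the dipolar term has been scaled to one. The problem is to show that at low temperature a long sample stays magnetized as $h\downarrow0$. Luttinger and Tisza \cite{LT} predicted from ground state energies that on the body-centered and face-centered cubic lattices dipoles order in this way even when $J=0$.

Several neighboring questions have been answered. Griffiths \cite{Gr} proved that the free energy at $h=0$ has a thermodynamic limit independent of the shape; see also \cite{BGW}. The limit in an applied field was recently obtained for classical vector dipoles on $\Z^3$ in ellipsoids \cite{JQ}. These results do not decide whether a phase transition occurs. Fr\"ohlich and Spencer \cite{FS} and Giuliani \cite{Gi} proved long-range order for dipoles on the simple cubic lattice by reflection positivity. That order is staggered and carries no net magnetization, and ferromagnetic exchange is not allowed (see the discussion in \cite{BC}). In the other direction, the Peierls argument tolerates long-range perturbations of a ferromagnet that decay like $|x|^{-s}$ with $s>d+1$ in dimension $d$ \cite{GGR,BCK}; see also \cite{EW} for recent work on competing interactions.

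Neither method applies directly to \eqref{model}. The kernel $D$ changes sign and is not absolutely summable, so the best deterministic bound on the cost of reversing a domain is of the order of its volume. Moreover, for a vertical mirror plane the exchange term is reflection positive if the reflection keeps the spins, while the dipolar term is reflection positive if it reverses them.

In this paper we prove spontaneous magnetization for \eqref{model} on tetragonal lattices, which include the three cubic ones. The only quantitative hypothesis is the positivity of an explicit number $\delta$, defined in \eqref{delta}, which bounds from below the energy of a vertical domain wall. If the inverse temperature satisfies $\beta\delta\ge C_0$, then a sample of $\ell\times\ell$ chains of length $M$, with open boundaries, obeys
\begin{equation}\label{intro}
 \frac1{|V|}\sum_{x\in V}\langle\sigma_x\rangle\ \ge\ 1-e^{-\beta\delta/2}-\frac{C'}{h}\Bigl(\frac1\ell+\frac\ell M\Bigr)
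 \qquad\text{for all }h>0 .
\end{equation}
The term $\ell/M$ is the demagnetizing effect of the two ends. A similar bound holds for the quantum model in a weak transverse field. For nearest neighbor exchange of strength $J\ge0$, we show that $\delta>0$ for all $J$ on the body-centered and face-centered cubic lattices. On the simple cubic lattice $\delta=J-J_c$ with $J_c\approx0.1643$, and this threshold cannot be lowered.

Our starting point is the treatment of the stray field by Di Fratta, Muratov, Rybakov and Slastikov \cite{DMRS}, which builds on principles going back to Brown \cite{Br}. They write the nonlocal stray field energy of a magnetization $\boldsymbol m$ as the extremum of a local functional of a potential, for example
\begin{equation}\label{maxp}
 \Es(\boldsymbol m)=\max_u\int_{\R^3}\Bigl(\boldsymbol m\cdot\nabla u-\frac12|\nabla u|^2\Bigr),
\end{equation}
and obtain localized bounds by inserting test potentials with a cutoff. We apply a lattice form of \eqref{maxp} to the Peierls transformation. When the spins in a vertical cylinder are reversed, we reverse the potential in the cylinder too and use the result as a test potential. The functional then changes only near the wall. In \cite{DMRS} the matching upper bound comes from a vector potential. Here it comes from the defect in the scalar principle, whose source is also concentrated near the wall.

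It remains to make the wall vertical and to bound the potential on it. Both follow from reflection positivity in \emph{horizontal} planes, where exchange and dipolar forces do not conflict. We use chessboard estimates and Gaussian domination in the form developed in \cite{FSS,FILS,FL,DLS}. The reflection positivity of dipolar forces is known from \cite{FILS,FS}. Reversing a domain and applying Jensen's inequality is an idea of Griffiths \cite{Gr}, and infrared bounds were combined with a Peierls argument in another setting in \cite{BF}.

Section \ref{s:setup} fixes the model and the function spaces. In section \ref{s:mag} we prove Theorem \ref{th:mag}, which isolates the stray field energy and estimates the cost of a reversal. Section \ref{s:rp} bounds the fluctuations of the potential. The main result, Theorem \ref{th:main}, is proved in section \ref{s:main}, and section \ref{s:cubic} applies it to the cubic lattices.

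\section{Mathematical setup}\label{s:setup}

We write $x=(x',x_3)\in\R^2\times\R$. Fix $a>0$ and $\epsilon\in\{0,1\}$. The lattice $\LL$ is the union of the vertical \emph{chains}
\begin{equation}
 \mathcal C_i:=\{(ai,\zeta(i)+n):n\in\Z\},\qquad \zeta(i):=\tfrac\epsilon2(i_1+i_2),\qquad i\in\Z^2 .
\end{equation}
The choices $(a,\epsilon)=(1,0)$, $(2^{-1/2},1)$ and $(1/2,1)$ give the simple, body-centered and face-centered cubic lattices. Every plane $x_3\in\frac12\Z$ is a mirror plane of $\LL$.

The exchange interaction $J:\LL\to\R$ is finitely supported. It is invariant under $x_3\mapsto-x_3$ and under the symmetries of the square acting on $x'$. We assume that
\begin{equation}\label{J}
 J(e_3)\ge0,\qquad J(x)=0\quad\text{if }|x_3|\ge1\text{ and }x\ne\pm e_3 .
\end{equation}
Set $W:=D-J$ away from the origin and $W(0):=0$. The letter $C$ denotes constants that depend only on $a$ and $\epsilon$, and $C'$ denotes constants that may also depend on $J$.

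Two uniformly magnetized chains at relative position $r\in\Z^2\setminus\{0\}$ are coupled, per unit length, by $I(r):=-\sum_{x\in\mathcal C_r}W(x)$. Since $D=-\partial_3^2|x|^{-1}$, Poisson summation gives
\begin{equation}\label{I}
 I(r)=\sum_{x\in\mathcal C_r}J(x)-d(r),\qquad
 d(r):=16\pi^2\sum_{n\ge1}n^2\cos(2\pi n\zeta(r))\,K_0(2\pi na|r|),
\end{equation}
where $K_0$ is the modified Bessel function. In particular, $I$ decays exponentially. We put
\begin{equation}\label{delta}
 I_1:=I((1,0)),\qquad \delta:=I_1-\frac12\sum_{|r|>1}|r_1|\,|I(r)| .
\end{equation}

Let $\Lambda:=\{1,\dots,\ell\}^2$, let $M\ge3$ be an integer, and let $V:=\{x\in\LL:x'\in a\Lambda,\ 0\le x_3<M\}$. The energy of the open sample is
\[
 H^{\mathrm o}(\sigma):=\frac12\sum_{x,y\in V}W(x-y)\sigma_x\sigma_y .
\]
We also regard $V$ as a subset of $\LL_M:=\LL/M\Z e_3$ and surround it by chains of plus spins. With $W_M(x):=\sum_{n\in\Z}W(x+nMe_3)$, the corresponding energy is
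\begin{equation}
 H^+(\sigma):=\frac12\sum_{x,y\in V}W_M(x-y)\sigma_x\sigma_y-\sum_{x\in V}\sigma_x\sum_{j\notin\Lambda}I(x'/a-j).
\end{equation}
All these sums converge absolutely.

To include a transverse field $\lambda\ge0$, we view a function $H(\sigma)$ as a diagonal operator on $(\mathbb C^2)^{\otimes V}$ and write
\[
 \HH:=H-\lambda\sum_{x\in V}X_x ,
\]
where the Pauli matrix $X_x$ flips the spin at $x$. Expansion in powers of $\lambda$ gives
\begin{equation}\label{path}
 \Tr e^{-\beta\HH}=\int\exp\Bigl(-\int_0^\beta H(\sigma(t))\,dt\Bigr)\prod_{x\in V}\nu(d\sigma_x).
\end{equation}
Here $\nu$ is the measure on $\beta$-periodic paths with values $\pm1$ that gives weight $\lambda^n\,dt_1\cdots dt_n$ to a path with a given initial value and jump times $t_1<\dots<t_n$, $n$ even. After normalization, the law of $\sigma(0)$ is that of the spins in the Gibbs state. For $\lambda=0$ the paths are constant and we recover the classical model. We will use the Peierls--Bogoliubov inequality
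\begin{equation}\label{PB}
 \Tr e^{-\beta(\HH+K)}\ge e^{-\beta\langle K\rangle}\Tr e^{-\beta\HH},
\end{equation}
in which $K$ is self-adjoint and $\langle\cdot\rangle$ is the Gibbs state of $\HH$.

We now introduce the operators that replace the Laplacian and its inverse. Label the site $(ai,\zeta(i)+n)$ by $(i,n)$. This identifies $\LL$ with $\Z^3$ and $\LL_M$ with $\Z^2\times\Z/M\Z$. A wave vector $\xi\in\R^3$ corresponds to the point
\[
 \theta(\xi):=(a\xi_1+\epsilon\xi_3/2,\ a\xi_2+\epsilon\xi_3/2,\ \xi_3)\in\T^3:=(\R/2\pi\Z)^3 .
\]
We take $\theta$ in $[-\pi,\pi]^3$ when writing $|\theta|$. For $p\in\R^2$ and $\theta\in\T^3\setminus\{0\}$, define
\begin{equation}\label{Gamma}
 g(p):=\frac{|p|/2}{\sinh(|p|/2)},\qquad
 \widehat\Gamma(\theta):=\frac{4\pi}{a^2}\sum_{\xi:\,\theta(\xi)=\theta}\frac{g(\xi')^2}{|\xi|^2},\qquad
 \widehat L:=1/\widehat\Gamma .
\end{equation}
Let $\ell^2_0$ be the space of real square summable functions on $\LL_M$ with zero sum on every chain, with inner product $(\cdot,\cdot)$. Their Fourier transforms live on $\T^2\times\Theta$, where $\Theta$ is the set of the $M-1$ nonzero multiples of $2\pi/M$ modulo $2\pi$. Let $\Gamma$ and $L$ be the Fourier multipliers on $\ell^2_0$ with symbols \eqref{Gamma}. We also set $(\partial\varphi)_x:=\varphi_{x+e_3}-\varphi_x$.

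\begin{proposition}\label{pr:Gamma}
The operators $\Gamma$ and $L$ are bounded, positive and inverse to each other. Moreover:
\begin{enumerate}[(i)]
\item $\widehat L$ extends smoothly to $\T^3$, and $\widehat L^{1/2}$ is Lipschitz. Thus $L$ is the convolution with the periodization of a rapidly decreasing kernel $L(z)$, $z\in\Z^3$, which does not depend on $M$.
\item $|1-e^{\mathrm i\theta_3}|^2\,\widehat\Gamma(\theta)\le C$, and
\begin{equation}\label{finite}
 \sum_{\theta_3\in\Theta}\int_{\T^2}\widehat\Gamma(\theta',\theta_3)\,d\theta'\le CM .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The function $g$ is positive and belongs to the Schwartz class. Hence the series in \eqref{Gamma} and its derivatives converge locally uniformly for $\theta\ne0$. Near $\theta=0$, the series equals $4\pi a^{-2}g(\xi')^2/|\xi|^2$, with $\xi$ a linear function of $\theta$, plus a smooth positive function. Therefore $\widehat L$ is smooth and
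\[
 C^{-1}|\theta|^2\le\widehat L(\theta)\le C|\theta|^2,\qquad |\nabla\widehat L(\theta)|\le C|\theta| .
\]
This gives (i) and the first bound in (ii). It also gives the boundedness of $\Gamma$, because $|\theta_3|\ge2\pi/M$ on $\Theta$. Finally, the integral in \eqref{finite} is at most $C(1+\log(\pi/|\theta_3|))$, and the sum of these numbers over $\Theta$ is at most $CM$.
\end{proof}

For finite $A\subset\Z^2$, let $\partial A$ be the set of nearest neighbor bonds between $A$ and its complement, and let $s:=1-2\cdot\mathbf 1_A$. Let $N_1$ and $N_2$ count the bonds of $\partial A$ parallel to the two axes, so that $N_1+N_2=|\partial A|$. Joining $i$ to $i+r$ by a translate of a fixed shortest lattice path, we obtain
\begin{equation}\label{count}
 \#\{i\in\Z^2:s_i\ne s_{i+r}\}\le|r_1|N_1+|r_2|N_2 .
\end{equation}
We also view $s$ as a function on $\LL_M$ that is constant on chains. Multiplication by $s$ preserves $\ell_0^2$ and commutes with $\partial$.

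\section{Magnetostatics of spin chains}\label{s:mag}

For a real function $\varphi$ on $\LL_M$ supported on finitely many chains, we define the \emph{stray field energy} and the \emph{potential} by
\begin{equation}
 \Es(\varphi):=\tfrac12(\partial\varphi,\Gamma\partial\varphi),\qquad U_\varphi:=\Gamma\partial\varphi .
\end{equation}
Spin configurations are extended by zero outside $V$ in these expressions. Up to sign, $\partial\varphi$ is the magnetic charge. A uniformly magnetized chain carries none.

Let $\cS:=\Z/2M\Z$. For $n\in\cS$, the \emph{slab} $\{n/2\le x_3\le(n+1)/2\}$ contains exactly one site of each chain, and each site lies in two slabs. Let $\sigma^{(n)}$ be the configuration on $\Z^2$ read from this slab, with value $+1$ outside $\Lambda$. For such a planar configuration $\tau$, put
\[
 H_\perp(\tau):=-\sum_{\{i,j\}\cap\Lambda\ne\emptyset}I(i-j)\tau_i\tau_j ,
\]
where the sum is over unordered pairs of distinct points.

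\begin{theorem}\label{th:mag}
The following statements hold.
\begin{enumerate}[(i)]
\item Up to an additive constant,
\begin{equation}\label{decomp}
 H^+(\sigma)=\Es(\sigma)-J(e_3)\sum_{x\in V}\sigma_x\sigma_{x+e_3}+\frac12\sum_{n\in\cS}H_\perp(\sigma^{(n)}).
\end{equation}
\item Let $q=\partial\sigma$ and $\cW(q,U):=(q,U)-\frac12(U,LU)$. For every $U\in\ell_0^2$,
\begin{equation}\label{gap}
 \Es(\sigma)=\cW(q,U)+\tfrac12\bigl(q-LU,\Gamma(q-LU)\bigr).
\end{equation}
In particular, $\Es(\sigma)=\max_U\cW(q,U)$, and the maximizer is $U_\sigma$.
\item Suppose that a probability law on spin configurations satisfies, for some $T_*>0$,
\begin{equation}\label{IR}
 \EE\,(U_\sigma,\psi)^2\le T_*\,(\psi,\Gamma\psi)\qquad\text{for all }\psi\in\ell^2_0 .
\end{equation}
Then for every $A\subset\Lambda$, with $s=1-2\cdot\mathbf 1_A$,
\begin{equation}\label{flip}
 \EE\bigl[\Es(s\sigma)-\Es(\sigma)\bigr]\le C\,T_*\,M\,|\partial A| .
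\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Consider the kernel
\begin{equation}\label{Dt}
 \widetilde D(x):=\int_{\R^2}e^{\mathrm ip\cdot x'}\,\frac{2\pi g(p)^2}{|p|}
 \Bigl(2e^{-|p||x_3|}-e^{-|p||x_3+1|}-e^{-|p||x_3-1|}\Bigr)\frac{dp}{(2\pi)^2}.
\end{equation}
For $|x_3|\ge1$ the bracket equals $-4\sinh^2(|p|/2)e^{-|p||x_3|}$. By the choice of $g$,
\begin{equation}\label{exact}
 \widetilde D(x)=-\int_{\R^2}e^{\mathrm ip\cdot x'}\,2\pi|p|\,e^{-|p||x_3|}\frac{dp}{(2\pi)^2}
 =-\partial_3^2\frac1{|x|}=D(x)\qquad(|x_3|\ge1).
\end{equation}
The sum of the absolute values of the bracket over $x_3+\Z$ is bounded uniformly in $p$, so we may sum under the integral sign. The sum telescopes, and hence $\widetilde D$ has zero sum on every chain.

Next, for $\omega>0$,
\begin{equation}\label{per}
 \sum_{n\in\Z}\frac{2\pi}{\omega}e^{-\omega|z+nM|}=\frac1M\sum_{k\in\frac{2\pi}M\Z}\frac{4\pi e^{\mathrm ikz}}{\omega^2+k^2}.
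\end{equation}
We insert this into \eqref{Dt} with $\omega=|p|$. The second difference in $x_3$ produces the factor $|1-e^{\mathrm ik}|^2$, which removes the terms with $k\in2\pi\Z$. Collecting the wave vectors $\xi=(p,k)$ with the same $\theta(\xi)$, we find that the periodization $\widetilde D_M$ has symbol $|1-e^{\mathrm i\theta_3}|^2\widehat\Gamma(\theta)$ for $\theta_3\in\Theta$, and zero for $\theta_3=0$. Therefore
\[
 \Es(\sigma)=\frac12\sum_{x,y\in V}\widetilde D_M(x-y)\sigma_x\sigma_y .
\]

It remains to identify $W-\widetilde D$. On a chain $\mathcal C_r$ with $r\ne0$, it vanishes for $|x_3|\ge1$ by \eqref{J} and \eqref{exact}, and its sum is $-I(r)$. If $\zeta(r)\in\Z$, it therefore equals $-I(r)$ at the site with $x_3=0$. Otherwise it equals $-I(r)/2$ at each of the sites with $x_3=\pm\frac12$. Two sites at the same height share two slabs, and two sites whose heights differ by $\frac12$ share one. These terms and the boundary field thus add up to the last sum in \eqref{decomp}. On $\mathcal C_0\setminus\{0\}$ the difference equals $-J(e_3)$ at $\pm e_3$ and vanishes elsewhere. Its value at the origin contributes a constant.

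\smallskip
(ii) Expand the last term of \eqref{gap} and use $\Gamma L=1$.

\smallskip
(iii) Write $U=U_\sigma$, so that $q=LU$. We apply \eqref{gap} to $s\sigma$ with the test potential $sU$. Since $s^2=1$,
\[
 \cW(sq,sU)=\Es(\sigma)+\tfrac12\bigl(U,(L-sLs)U\bigr),\qquad sq-LsU=[s,L]U .
\]
Consequently,
\begin{equation}\label{two}
 \Es(s\sigma)-\Es(\sigma)=\tfrac12\bigl(U,(L-sLs)U\bigr)+\tfrac12\bigl\|\Gamma^{1/2}[s,L]U\bigr\|^2 .
\end{equation}

To estimate the first term, take for $\psi$ in \eqref{IR} the projection onto $\ell_0^2$ of the unit mass at $x$. By \eqref{finite}, this gives $\EE\,U_x^2\le CT_*$ for all $x$. Proposition \ref{pr:Gamma}(i) and \eqref{count} then yield
\[
 \EE\bigl|\bigl(U,(L-sLs)U\bigr)\bigr|\le CT_*M\sum_{z\in\Z^3}|L(z)|\;\#\{i:s_i\ne s_{i+z'}\}\le CT_*M|\partial A| .
\]

For the second term, expand the norm in an orthonormal basis of $\ell^2_0$ and apply \eqref{IR} to each coefficient. With $\chi:=\mathbf 1_A$, we get a bound by a Hilbert--Schmidt norm:
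\[
 \EE\bigl\|\Gamma^{1/2}[s,L]U\bigr\|^2\le4T_*\bigl\|\Gamma^{1/2}[\chi,L]\Gamma^{1/2}\bigr\|_{\mathrm{HS}}^2 .
\]
The Leibniz rule for commutators gives
\[
 \Gamma^{1/2}[\chi,L]\Gamma^{1/2}=\Gamma^{1/2}[\chi,L^{1/2}]+[\chi,L^{1/2}]\Gamma^{1/2},
\]
and the two summands are adjoint up to sign. They preserve $\theta_3$, because $\chi$ is constant on chains. Computing in Fourier variables, we find
\begin{align*}
 \bigl\|\Gamma^{1/2}[\chi,L^{1/2}]\bigr\|_{\mathrm{HS}}^2
 &=\sum_{\theta_3\in\Theta}\iint\widehat\Gamma(\theta)\,|\widehat\chi(\kappa)|^2\,
 \bigl|\widehat L^{1/2}(\theta'+\kappa,\theta_3)-\widehat L^{1/2}(\theta)\bigr|^2\frac{d\theta'\,d\kappa}{(2\pi)^4}\\
 &\le CM\int_{[-\pi,\pi]^2}|\kappa|^2|\widehat\chi(\kappa)|^2\,d\kappa\ \le\ CM|\partial A| .
\end{align*}
The first inequality uses the Lipschitz continuity of $\widehat L^{1/2}$ and \eqref{finite}. The second follows from $|\kappa|^2\le C\sum_j|1-e^{\mathrm i\kappa_j}|^2$ and Plancherel's identity. This proves \eqref{flip}.
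\end{proof}

\begin{remark}
The kernel $\widetilde D$ has a micromagnetic meaning. It is the interaction of two vertically magnetized plates of unit thickness whose horizontal profile has Fourier transform $g$. The profile is chosen so that, above and below the plate, the field is exactly that of a point dipole. The magnetic charges then lie on mirror planes of the lattice, which is what makes the argument of the next section possible.
\end{remark}

\section{Fluctuations of the potential}\label{s:rp}

We now verify \eqref{IR}. It will be needed for a Hamiltonian that is modified along a vertical wall, so we allow an arbitrary perturbation within the slabs.

Fix a real function $w$ of the planar configuration. Let $\cN\subset\cS$, and let $\eta:\LL_M\to\R$ be supported on finitely many chains. We set
\begin{equation}
 H_{\cN,\eta}(\sigma):=H^+(\sigma)-\Es(\sigma)+\Es(\sigma+\eta)-\sum_{n\in\cN}w(\sigma^{(n)}),
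\end{equation}
and $Z(\cN,\eta):=\Tr e^{-\beta\HH_{\cN,\eta}}$. We abbreviate $Z(\cN):=Z(\cN,0)$.

\begin{proposition}\label{pr:rp}
For every $w$, the following statements hold.
\begin{enumerate}[(i)]
\item $Z(\{n\})/Z(\emptyset)\le\bigl(Z(\cS)/Z(\emptyset)\bigr)^{1/(2M)}$ for all $n\in\cS$.
\item $Z(\cS,\eta)\le Z(\cS)$ for all $\eta$.
\item The law of the spins in the Gibbs state of $\HH_{\cS,0}$ satisfies \eqref{IR} with $T_*=\beta^{-1}+C\sqrt\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Reflection inequality.}
Let $\vartheta$ be the reflection in a plane $x_3\in\frac12\Z$. On $\LL_M$ it fixes two planes. These bound two closed halves, each made of $M$ slabs. Let $(\cN^+,\eta^+)$ and $(\cN^-,\eta^-)$ be the $\vartheta$-symmetric pairs that agree with $(\cN,\eta)$ on the upper and on the lower half, respectively. We claim that
\begin{equation}\label{CS}
 Z(\cN,\eta)^2\le Z(\cN^+,\eta^+)\,Z(\cN^-,\eta^-).
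\end{equation}

Shifting heights, we may take the upper half to be $0\le x_3\le M/2$. We place the charge $(\partial\varphi)_x$ at the midpoint $y=x+e_3/2$ of its bond. On midpoints in the upper half, define
\[
 \rho[\varphi](y):=\begin{cases}
 \varphi(y+e_3/2),&y_3=0,\\
 \varphi(y+e_3/2)-\varphi(y-e_3/2),&0<y_3<M/2,\\
 -\varphi(y-e_3/2),&y_3=M/2,
 \end{cases}
\]
and set $\rho[\varphi]:=0$ elsewhere. Then $\rho[\varphi]$ depends only on the values of $\varphi$ in the upper half, and
\begin{equation}\label{split}
 \partial\varphi=\rho[\varphi]-\rho[\varphi\circ\vartheta]\circ\vartheta .
\end{equation}

The two pieces need not be neutral, so we introduce a mass $\mu>0$. With $\omega:=(|p|^2+\mu^2)^{1/2}$, let $\Gamma_\mu$ be the kernel, $M$-periodic in $x_3$, given by
\[
 \Gamma_\mu(x):=\int_{\R^2}e^{\mathrm ip\cdot x'}\,2\pi g(p)^2\,\frac{\cosh(\omega(M/2-x_3))}{\omega\sinh(\omega M/2)}\,\frac{dp}{(2\pi)^2},
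 \qquad0\le x_3\le M .
\]
By \eqref{per}, its symbol is obtained from \eqref{Gamma} on replacing $|\xi|^2$ by $|\xi|^2+\mu^2$. Thus $(\partial\varphi,\Gamma_\mu\partial\varphi)\to2\Es(\varphi)$ as $\mu\downarrow0$, and it suffices to prove \eqref{CS} with $\Gamma_\mu$ in place of $\Gamma$.

Write $\rho=\rho[\varphi]$ and $\tilde\rho=\rho[\varphi\circ\vartheta]$. By \eqref{split},
\[
 \tfrac12(\partial\varphi,\Gamma_\mu\partial\varphi)
 =\tfrac12(\rho,\Gamma_\mu\rho)+\tfrac12(\tilde\rho,\Gamma_\mu\tilde\rho)
 -\sum_{y,\tilde y}\rho(y)\,\Gamma_\mu(y-\vartheta\tilde y)\,\tilde\rho(\tilde y).
\]
The last sum is a positive semidefinite bilinear form. Indeed, the vertical argument of $\Gamma_\mu$ is $y_3+\tilde y_3\in[0,M]$, and
\[
 2\cosh\bigl(\omega(M/2-y_3-\tilde y_3)\bigr)=\sum_\pm e^{\pm\omega(M/4-y_3)}\,e^{\pm\omega(M/4-\tilde y_3)} .
\]
We use this with $\varphi=\sigma+\eta$. Every slab term of $H_{\cN,\eta}$ belongs to one half. So does every vertical exchange term, except those whose bond has its midpoint on a fixed plane. These have the form $-J(e_3)\sigma_x\sigma_{\vartheta x}$, with $J(e_3)\ge0$. Hence
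\[
 H_{\cN,\eta}(\sigma)=F_+(\sigma)+F_-(\sigma\circ\vartheta)-Q\bigl(v_+(\sigma),v_-(\sigma\circ\vartheta)\bigr).
\]
Here $F_\pm$ and the vectors $v_\pm$ depend only on spins in the upper half, and $Q$ is a positive semidefinite bilinear form. Taking all subscripts equal to $+$, or all equal to $-$, gives $H_{\cN^\pm,\eta^\pm}$.

Insert this into \eqref{path} and fix the paths at the sites on the two planes. The paths in the two open halves are integrated against the same product measure, and $\exp\int_0^\beta Q(v(t),\tilde v(t))\,dt$ is a positive semidefinite kernel. We apply the Cauchy--Schwarz inequality to this kernel, and then to the integral over the paths on the planes. The result is \eqref{CS}.

\medskip\noindent
\textbf{Step 2. Chessboard estimate.}
Let
\[
 R(\cN):=Z(\cN)\,Z(\emptyset)^{|\cN|/(2M)-1}\,Z(\cS)^{-|\cN|/(2M)} .
\]
Since $|\cN^+|+|\cN^-|=2|\cN|$, \eqref{CS} gives $R(\cN)^2\le R(\cN^+)R(\cN^-)$. Thus, if $\cN$ maximizes $R$, so do $\cN^\pm$. If a maximizer contains $k\ge1$ consecutive slabs, reflection at an end of this run yields a maximizer with $\min(2k,2M)$ consecutive slabs. Therefore $\emptyset$ or $\cS$ is a maximizer. As $R(\emptyset)=R(\cS)=1$, we have $R\le1$, and (i) follows.

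\medskip\noindent
\textbf{Step 3. Gaussian domination.}
Let $\eta$ range over the functions supported on a fixed finite set of chains. Then $Z(\cS,\eta)$ is a continuous function of $\partial\eta$. It tends to zero as $\|\partial\eta\|\to\infty$, since $\Gamma\ge C^{-1}$. Choose a maximizer for which the number $N(\eta)$ of bonds with $\partial\eta\ne0$ is smallest.

If $N(\eta)>0$, reflect in the plane through the midpoint of such a bond. By \eqref{CS}, both $\eta^\pm$ are maximizers. Their differences vanish on the bonds with midpoints on the fixed planes, so $N(\eta^+)+N(\eta^-)\le2N(\eta)-2$. This contradicts the choice of $\eta$. Hence $\partial\eta=0$, which proves (ii).

\medskip\noindent
\textbf{Step 4. Infrared bound.}
By density, it suffices to treat finitely supported $\psi\in\ell_0^2$. Any such $\psi$ has the form $\partial\eta$. Write $\HH=\HH_{\cS,0}$, $Z=Z(\cS)$ and $O(\sigma):=(U_\sigma,\psi)$. For $u\in\R$,
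\[
 \Es(\sigma+u\eta)=\Es(\sigma)+uO(\sigma)+\tfrac12u^2(\psi,\Gamma\psi).
\]
Expanding $Z(\cS,u\eta)\le Z$ to second order in $u$, we obtain $\langle O\rangle=0$ and
\begin{equation}\label{duh}
 G:=\frac1Z\int_0^1\Tr\bigl(Oe^{-t\beta\HH}Oe^{-(1-t)\beta\HH}\bigr)\,dt\le\beta^{-1}(\psi,\Gamma\psi).
\end{equation}
If $\lambda=0$, then $G=\langle O^2\rangle$ and we are done.

In general we compare $\langle O^2\rangle$ with $G$ as in \cite{DLS}. In an eigenbasis of $\HH$ with eigenvalues $E_j$, put
\[
 y_{jk}:=\frac{\beta(E_j-E_k)}2,\qquad
 \pi_{jk}:=Z^{-1}|O_{jk}|^2e^{-\beta(E_j+E_k)/2}\,\frac{\sinh y_{jk}}{y_{jk}} .
\]
Then
\[
 G=\sum\pi_{jk},\qquad \langle O^2\rangle=\sum\pi_{jk}\,y_{jk}\coth y_{jk},\qquad
 \beta\langle[O,[\HH,O]]\rangle=4\sum\pi_{jk}\,y_{jk}^2 .
\]
Since $y\coth y\le1+|y|$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{FB}
 \langle O^2\rangle\le G+\tfrac12\bigl(\beta G\,\langle[O,[\HH,O]]\rangle\bigr)^{1/2}.
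\end{equation}
Now $O=\sum_{x\in V}c_x\sigma_x$ with $c=\partial^*\Gamma\psi$. By Proposition \ref{pr:Gamma}(ii),
\[
 [O,[\HH,O]]=4\lambda\sum_{x\in V}c_x^2X_x\le4\lambda\|c\|^2\le C\lambda\,(\psi,\Gamma\psi).
\]
Together with \eqref{duh} and \eqref{FB}, this proves (iii).
\end{proof}

\section{Spontaneous magnetization}\label{s:main}

Let $\langle\cdot\rangle^+$ be the Gibbs state of $\HH^+$. Let $\langle\cdot\rangle_h^{\mathrm o}$ be the Gibbs state of $\HH^{\mathrm o}-h\sum_x\sigma_x$, and let
\[
 f(h):=-\frac1{\beta|V|}\log\Tr\exp\Bigl(-\beta\Bigl(\HH^{\mathrm o}-h\sum_{x\in V}\sigma_x\Bigr)\Bigr)
\]
be the free energy per site of the open sample. For $\delta>0$, we define
\begin{equation}\label{t0}
 t_0:=\min\Bigl\{\beta,\ \frac1{16I_1}\log\frac{\delta}{8\lambda}\Bigr\},\qquad m:=1-e^{-t_0\delta/2},
\end{equation}
with $t_0=\beta$ when $\lambda=0$.

\begin{theorem}\label{th:main}
There is a constant $C_0$, depending only on the lattice, with the following property. Assume \eqref{J} and
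\begin{equation}\label{hyp}
 \delta>0,\qquad t_0\delta\ge C_0,\qquad C_0\sqrt\lambda\le\delta .
\end{equation}
Then for all $\ell\ge1$ and $M\ge3$:
\begin{enumerate}[(i)]
\item $\langle\sigma_x\rangle^+\ge m$ for every $x\in V$.
\item For every $h\in\R$,
\begin{equation}\label{kink}
 f(h)\le f(0)-m|h|+C'\Bigl(\frac1\ell+\frac\ell M\Bigr),
\end{equation}
and for every $h>0$,
\begin{equation}\label{magn}
 \frac1{|V|}\sum_{x\in V}\langle\sigma_x\rangle^{\mathrm o}_h\ge m-\frac{C'}h\Bigl(\frac1\ell+\frac\ell M\Bigr).
\end{equation}
\end{enumerate}
In particular, the spontaneous magnetization satisfies
\[
 \liminf_{h\downarrow0}\ \liminf_{\ell\to\infty,\ M/\ell\to\infty}\ \frac1{|V|}\sum_{x\in V}\langle\sigma_x\rangle^{\mathrm o}_h\ \ge\ m\ >\ 0 .
\]
\end{theorem}

For $\lambda=0$, condition \eqref{hyp} reads $\beta\delta\ge C_0$, and \eqref{magn} is \eqref{intro}. Whenever $\delta>0$, the condition holds for all sufficiently large $\beta$ and sufficiently small $\lambda$.

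\begin{proof}
We take $C_0\ge100$. Fix $n\in\cS$ and a nonempty set $A\subset\Lambda$. Let $s=1-2\cdot\mathbf 1_A$ and
\[
 b_A(\tau):=\sum_{\{i,j\}\in\partial A}\tau_i\tau_j .
\]
We use the notation of section \ref{s:rp} with $w:=-I_1b_A$. Thus $H_{\cS,0}$ is obtained from $H^+$ by reversing, in every slab, the sign of the nearest neighbor couplings $I_1$ across $\partial A$.

\medskip\noindent
\textbf{Step 1. Free energy of a vertical wall.}
The map $\sigma\mapsto s\sigma$ does not change the vertical exchange terms. By \eqref{decomp},
\[
 H^+(s\sigma)-H_{\cS,0}(\sigma)=\Es(s\sigma)-\Es(\sigma)
 +\sum_{k\in\cS}\ \sum_{\substack{i\in A,\ j\notin A\\|i-j|>1}}I(i-j)\,\sigma_i^{(k)}\sigma_j^{(k)} .
\]
By \eqref{count} and the symmetries of $I$, the inner sum is at most
\[
 \frac12\sum_{|r|>1}|I(r)|\bigl(|r_1|N_1+|r_2|N_2\bigr)=(I_1-\delta)|\partial A| .
\]
We take the expectation in the Gibbs state of $\HH_{\cS,0}$. By Proposition \ref{pr:rp}(iii) and Theorem \ref{th:mag}(iii), the stray field terms contribute at most $C(\beta^{-1}+\sqrt\lambda)M|\partial A|$. Since $\beta\ge t_0$, condition \eqref{hyp} with $C_0$ large makes this at most $\frac12\delta M|\partial A|$. Hence
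\[
 \bigl\langle H^+(s\sigma)-H_{\cS,0}(\sigma)\bigr\rangle\le2M\bigl(I_1-\tfrac34\delta\bigr)|\partial A| .
\]
The operator $H^+(s\sigma)-\lambda\sum_xX_x$ is conjugate to $\HH^+$ by the product of the $X_x$ over the chains in $A$. Its partition function is therefore $Z(\emptyset)$. By \eqref{PB},
\[
 Z(\cS)/Z(\emptyset)\le\exp\bigl(2\beta M(I_1-\tfrac34\delta)|\partial A|\bigr),
\]
and Proposition \ref{pr:rp}(i) yields
\begin{equation}\label{one}
 Z(\{n\})/Z(\emptyset)\le\exp\bigl(\beta(I_1-\tfrac34\delta)|\partial A|\bigr).
\end{equation}

\medskip\noindent
\textbf{Step 2. Probability of a contour.}
Let $\PP$ and $\EE$ refer to the normalized path measure \eqref{path} of $\HH^+$, and write $b(t):=b_A(\sigma^{(n)}(t))$. We show that
\begin{equation}\label{peierls}
 \PP\bigl(b(0)=-|\partial A|\bigr)\le2\exp\bigl(-\tfrac14t_0\delta|\partial A|\bigr).
\end{equation}
For any self-adjoint $\HH'$, H\"older's inequality for traces gives
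\begin{equation}\label{holder}
 \frac{\Tr\bigl(e^{-t_0\HH'}e^{-(\beta-t_0)\HH^+}\bigr)}{Z(\emptyset)}\le\Bigl(\frac{\Tr e^{-\beta\HH'}}{Z(\emptyset)}\Bigr)^{t_0/\beta}.
\end{equation}
Taking $\HH'=\HH_{\{n\},0}$ and using \eqref{one}, we get
\begin{equation}\label{mom}
 \EE\exp\Bigl(-I_1\int_0^{t_0}b(t)\,dt\Bigr)\le\exp\bigl(t_0(I_1-\tfrac34\delta)|\partial A|\bigr).
\end{equation}

The function $b$ involves at most $2|\partial A|$ sites of $V$. Let $\mathsf n$ be the total number of jumps at these sites during $[0,t_0]$, and let $\mathsf n_0:=\delta|\partial A|/(32I_1)$. Each jump changes $b$ by at most $8$. If $b(0)=-|\partial A|$ and $\mathsf n\le\mathsf n_0$, then $-I_1b(t)\ge(I_1-\frac14\delta)|\partial A|$ throughout $[0,t_0]$. By \eqref{mom} and Markov's inequality,
\[
 \PP\bigl(b(0)=-|\partial A|,\ \mathsf n\le\mathsf n_0\bigr)\le\exp\bigl(-\tfrac12t_0\delta|\partial A|\bigr).
\]
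For $\lambda=0$ there are no jumps, and this proves \eqref{peierls}.

For $\lambda>0$, set $\gamma:=16I_1t_0$, so that $\lambda e^\gamma\le\delta/8$ by \eqref{t0}. Let $\HH'$ be obtained from $\HH^+$ on replacing $\lambda$ by $\lambda e^\gamma$ at the sites involved in $b$. Then $\|\HH'-\HH^+\|\le\frac14\delta|\partial A|$, and the left side of \eqref{holder} equals $\EE\,e^{\gamma\mathsf n}$. Therefore
\[
 \PP(\mathsf n>\mathsf n_0)\le\exp\bigl(-\gamma\mathsf n_0+\tfrac14t_0\delta|\partial A|\bigr)=\exp\bigl(-\tfrac14t_0\delta|\partial A|\bigr).
\]
Adding the two bounds gives \eqref{peierls}.

\medskip\noindent
\textbf{Step 3. Summation over contours.}
Suppose that $\sigma_x=-1$, where $x$ lies in the slab $n$ and on the chain $\mathcal C_i$. Take the nearest neighbor cluster of minus spins of $\sigma^{(n)}$ that contains $i$, and let $A$ be this cluster with its holes filled. Then $A\subset\Lambda$, and the bonds dual to $\partial A$ form a simple circuit around $i$. Every bond of $\partial A$ joins a minus spin to a plus spin, so $b_A(\sigma^{(n)})=-|\partial A|$. There are at most $k3^k$ simple circuits of length $k$ around $i$. By \eqref{peierls} and $t_0\delta\ge100$,
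\[
 1-\langle\sigma_x\rangle^+=2\,\PP(\sigma_x(0)=-1)\le4\sum_{k\ge4}k\,3^ke^{-t_0\delta k/4}\le e^{-t_0\delta/2}.
\]
This proves (i).

\medskip\noindent
\textbf{Step 4. The open sample.}
Let $V_\infty\subset\LL$ be the union of the chains $\mathcal C_i$ with $i\in\Lambda$. For every $\sigma$,
\[
 |H^+(\sigma)-H^{\mathrm o}(\sigma)|\le\frac12\sum_{x\in V}\sum_{y\in V_\infty\setminus V}|W(x-y)|
 +M\sum_{i\in\Lambda,\ j\notin\Lambda}|I(i-j)| .
\]
The last term is at most $C'\ell M$, since $I$ decays exponentially.

In the first term, consider a horizontal layer of $V_\infty\setminus V$ at vertical distance $u\in\{\frac12,1,\frac32,\dots\}$ from $x$. It contributes at most $C'\min(u^{-1},\ell^2u^{-3})$ to the sum over $y$. There are at most $Cu$ pairs of layers at distance $u$ with one layer in $V$ and the other outside. Each layer has at most $\ell^2$ sites. The first term is therefore at most $C'\ell^2\sum_u\min(1,\ell^2u^{-2})\le C'\ell^3$.

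Let $f^+(h)$ be defined like $f(h)$, with $\HH^+$ in place of $\HH^{\mathrm o}$. Since $|V|=\ell^2M$, we have shown that
\[
 |f(h)-f^+(h)|\le C'\Bigl(\frac1\ell+\frac\ell M\Bigr)\qquad\text{for all }h .
\]
By \eqref{PB} and (i), $f^+(h)\le f^+(0)-mh$ for $h\ge0$. As $f$ is even, \eqref{kink} follows. Finally, $f$ is concave, so $-f'(h)\ge(f(0)-f(h))/h$ for $h>0$. This is \eqref{magn}.
\end{proof}

\begin{remark}
By \eqref{kink}, every limit of the free energy along long samples has a corner at $h=0$. The bounds are uniform as $\beta\to\infty$, so they also cover the quantum model at zero temperature. Since $C_0$ does not depend on $J$, the classical model is ordered at all temperatures up to $\delta/C_0$. For strong exchange this is of the order of the exchange constant.
\end{remark}

\section{Cubic lattices}\label{s:cubic}

In this section the exchange interaction equals a constant $J\ge0$ between nearest neighbors and vanishes otherwise. Assumption \eqref{J} then holds on all three cubic lattices, with the conventional cubic cell as the unit of length. For the simple cubic lattice we define
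\begin{equation}
 J_c:=8\pi^2\sum_{r\in\Z^2\setminus\{0\}}|r_1|\sum_{n\ge1}n^2K_0(2\pi n|r|)\approx0.1643 .
\end{equation}
The ground states of that model were studied in the physics literature \cite{KB}, and we do not claim this number as new.

\begin{theorem}\label{th:cubic}
The following statements hold.
\begin{enumerate}[(i)]
\item On the simple cubic lattice, $\delta=J-J_c$. If $J<J_c$ and $\lambda=0$, there is $c>0$ such that $|V|^{-1}\sum_x\langle\sigma_x\rangle^+\le1-c$ for all large $\beta$ and $\ell$.
\item On the body-centered cubic lattice, $\delta\ge0.6+2J$.
\item On the face-centered cubic lattice, $\delta\ge0.8$.
\end{enumerate}
Consequently, at low temperature and for small $\lambda\ge0$, there is spontaneous magnetization for all $J>J_c$ in case (i), and for all $J\ge0$ in cases (ii) and (iii).
\end{theorem}

\begin{proof}
(i) Here $\zeta=0$, so $d(r)>0$ for all $r$, and $J_c=\frac12\sum_r|r_1|d(r)$. Since $I_1=J-d((1,0))$ and $I(r)=-d(r)$ for $|r|>1$, we obtain $\delta=J-J_c$.

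Now let $J<J_c$. A straight wall in the planar model has energy $\sum_r|r_1|I(r)=2(J-J_c)<0$ per unit length. Consider configurations that are constant on chains and alternate in sign on bands of a large fixed width in $i_1$. They have $\Es=0$. By \eqref{decomp}, there is $e_0>0$ such that $\min H^+\le H^+(\mathbf 1)-e_0|V|$ for all large $\ell$, where $\mathbf 1$ is the plus configuration. The entropy is at most $|V|\log2$, so
\[
 \langle H^+\rangle^+\le H^+(\mathbf 1)-\bigl(e_0-\beta^{-1}\log2\bigr)|V| .
\]
On the other hand, \eqref{decomp} and $\Es\ge0$ give
\[
 H^+(\sigma)\ge H^+(\mathbf 1)-2\,\#\{x:\sigma_x=-1\}\sum_{r\ne0}|I(r)| .
\]
The mean density of minus spins is therefore bounded away from zero for large $\beta$.

\smallskip
(ii) and (iii) We first take $J=0$. Let $k(\rho):=e^{-2\pi\rho}/(2\sqrt\rho)$. The formula
\[
 K_0(t)=\frac{e^{-t}}{\sqrt{2t}}\int_0^\infty e^{-u}u^{-1/2}\Bigl(1+\frac u{2t}\Bigr)^{-1/2}du
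\]
shows that $e^tK_0(t)$ is decreasing and that
\[
 \Bigl(1-\frac1{16\pi\rho}\Bigr)k(\rho)\le K_0(2\pi\rho)\le k(\rho).
\]
For $r=(1,0)$, the series in \eqref{I} alternates, and its terms decrease in absolute value because $a\ge\frac12$. Hence
\[
 \frac{I_1}{16\pi^2}\ge S_1(a):=\Bigl(1-\frac1{16\pi a}\Bigr)k(a)-4k(2a).
\]
For $|r|>1$ we have $a|r|\ge2^{-1/2}$, and so
\[
 \frac{|I(r)|}{16\pi^2}\le k(a|r|)\sum_{n\ge1}n^{3/2}e^{-\sqrt2\pi(n-1)}\le1.04\,k(a|r|).
\]
The sum of $|r_1|/2$ over the points with $\max(|r_1|,|r_2|)=n$ equals $3n^2$. Writing out the points with $n\le2$, we get
\[
 \frac12\sum_{|r|>1}|r_1|k(a|r|)\le S_2(a):=2k(\sqrt2a)+2k(2a)+6k(\sqrt5a)+4k(\sqrt8a)+3\sum_{n\ge3}n^2k(na).
\]
Thus $\delta\ge16\pi^2\bigl(S_1(a)-1.04\,S_2(a)\bigr)$. Evaluating these elementary expressions gives
\[
\begin{array}{c|c|c|c}
 a&S_1(a)&S_2(a)&16\pi^2(S_1-1.04\,S_2)\\\hline
 2^{-1/2}&\ge0.0065&\le0.0022&>0.6\\
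 1/2&\ge0.0256&\le0.0196&>0.8
\end{array}
\]

Finally, let $J>0$. On the body-centered lattice, exchange adds $2J$ to $I_1$ and leaves $I(r)$ unchanged for $|r|>1$. On the face-centered lattice, it adds $2J$ to $I_1$ and $J$ to the four couplings $I((\pm1,\pm1))$. The latter changes the subtracted term in \eqref{delta} by at most $2J$. This proves (ii) and (iii). The last assertion follows from Theorem \ref{th:main}.
\end{proof}

\begin{remark}
The case $J=0$ of (ii) and (iii) confirms the prediction of \cite{LT} at positive temperature for dipoles constrained to a cube axis. Freely rotating dipoles and Heisenberg exchange are not covered. Reflection in a horizontal plane reverses the horizontal components of a magnetic moment, and Step 1 of Proposition \ref{pr:rp} does not extend to those models.
\end{remark}

\end{document}
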